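\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}
\title[Lyapunov Exponents of Generic Non-Invertible Maps]{Generic Simplicity of the Lyapunov Spectrum for Non-Invertible Conservative Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a $C^1$-generic non-invertible volume-preserving local diffeomorphism of a closed manifold has simple Lyapunov spectrum at almost every point. On an open and dense set of such maps, the integrated exponents are distinct and non-zero. Likewise, over any non-invertible ergodic map, an open and dense set of continuous $\SL(d,\R)$ cocycles has simple spectrum. Thus the generic picture found by Ma\~n\'e, Bochi and Viana is reversed once invertibility is dropped.
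\end{abstract}
\maketitle

Consider $C^1$ local diffeomorphisms $f$ of a closed connected Riemannian manifold $M$ of dimension $d\ge 2$ that preserve the normalized volume $m$. This means that
\begin{equation}\label{cons}
\sum_{f(x)=y} p_f(x)=1 \quad\text{for all } y\in M, \qquad p_f=|\det Df|^{-1}.
\end{equation}
Let $\cE$ be the set of such maps that are not one-to-one. With the $C^1$ topology, it is a Baire space. Each $f\in\cE$ is a covering of degree at least two, so $\max p_f<1$. Examples are the endomorphisms of $\T^d$ given by integer matrices $L$ with $|\det L|\ge2$, composed with arbitrary volume-preserving diffeomorphisms.

By Oseledets' theorem, the Lyapunov exponents
$$
\lambda_k(f,x)=\lim_{n\to\infty}\frac1n\log s_k(Df^n(x)),\qquad 1\le k\le d,
$$
exist for almost every $x$. Here $s_1\ge\dots\ge s_d$ denote singular values.

For diffeomorphisms, the $C^1$-generic exponents are as degenerate as they can be. Bochi \cite{b}, following Ma\~n\'e, proved that a generic area-preserving diffeomorphism of a surface is either Anosov or has zero exponents almost everywhere. In any dimension, Bochi and Viana \cite{bv} showed that the Oseledets splitting is generically trivial or dominated along almost every orbit. These papers also prove the corresponding statements for continuous cocycles over ergodic homeomorphisms.

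In the non-invertible case, what is known consists of open sets of counterexamples. Viana and Yang \cite{vy} found $C^0$-open sets of $\SL(2,\R)$ cocycles over expanding circle maps that have positive exponent without being uniformly hyperbolic. Andersson, Carrasco and Saghin \cite{acs} constructed $C^1$-open sets of non-uniformly hyperbolic conservative maps of $\T^2$ with no dominated splitting, by composing linear maps with strong shears. More homotopy classes were treated in \cite{j,rv}. To our knowledge, it has remained open, even on $\T^2$, whether such behavior is typical or whether the Ma\~n\'e--Bochi alternative survives elsewhere in $\cE$. We show that it is typical.

\begin{theorem}\label{simple}
For every $f$ in a residual subset of $\cE$,
$$
\lambda_1(f,x)>\lambda_2(f,x)>\dots>\lambda_d(f,x)\quad\text{for almost every } x\in M.
$$
\end{theorem}

\begin{theorem}\label{nonzero}
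For every $f$ in an open and dense subset of $\cE$, the numbers $\int\lambda_k(f,x)\,dm(x)$, $1\le k\le d$, are distinct and non-zero.
\end{theorem}

\noindent\textit{Remark.} No ergodicity, domination, or condition on the homotopy class is assumed. Every ergodic map in the set of Theorem~\ref{nonzero} has simple, non-zero exponents almost everywhere. We do not prove that ergodicity is generic, and so we do not obtain almost everywhere non-vanishing for the generic map.

\medskip

Since $\sum_k\lambda_k\ge-\log\max p_f$, the top exponent is always positive. On surfaces, Theorem~\ref{nonzero} therefore gives the following.

\begin{coro}
If $d=2$, then for every $f$ in an open and dense subset of $\cE$, both Lyapunov exponents are non-zero on a set of positive area.
\end{coro}

For linear cocycles, non-invertibility of the base is the only hypothesis needed.

\begin{theorem}\label{cocycle}
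Let $T$ be a continuous map of a compact metric space $X$, and let $\mu$ be an ergodic probability measure. Suppose that $T$ is not one-to-one on any set of full measure. Then, for $d\ge2$, the cocycles with $d$ distinct Lyapunov exponents contain an open and dense subset of $C(X,\SL(d,\R))$.
\end{theorem}

The guiding idea is taken from Damanik and Killip \cite{dk}. They lifted the doubling map to the two-sided shift and observed that the digits of the past are then left undetermined by the potential on the half-line. By Kotani's theory \cite{k}, this alone makes the Lyapunov exponent positive at almost every energy. We also pass to the space of pasts. There is no energy to vary here, so we perturb the map at random. Different pasts of one point then meet independent perturbations, and consequently no tangent vector can be slow for more than a small proportion of them. This can be verified in finite time, and hence it persists under further perturbation.

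Several tools come from elsewhere. Averaging the expansion of a vector over all preimages, as in Lemma~\ref{sandwich}, is the device of \cite{acs}. Lemma~\ref{gap} adapts Virtser's $L^2$ proof of Furstenberg's theorem \cite{v}; related gap estimates for perturbed matrix products appear in \cite{afgq}. Moving an exponent by a local perturbation goes back to \cite{sw,bb}, where the splitting is dominated. Lemma~\ref{pair} uses Morrey's observation \cite{m} that quasi-affine functions are affine along rank-one lines. For random products of conservative surface diffeomorphisms, generic positivity is due to Obata and Poletti \cite{op}.

\medskip

We begin with notation. Cover $M$, up to a null set, by finitely many disjoint open sets, each relatively compact in a smooth chart in which $m$ is Lebesgue measure. We use these charts to identify tangent spaces with Euclidean $\R^d$. This changes norms by bounded factors only. For an invertible matrix $A$, put
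$$
\|A\|_k=\|{\wedge^k}A\|=s_1\cdots s_k,\qquad
\Delta_k(A)=\log\frac{s_k}{s_{k+1}}=\log\frac{\|A\|_k^2}{\|A\|_{k-1}\|A\|_{k+1}},
$$
with $\|A\|_0=1$. For $v\in\wedge^k\R^d$, we write $Av$ for $(\wedge^kA)v$.

By \eqref{cons}, we may define a Markov chain $y_0,y_1,\dots$ by choosing $y_i\in f^{-1}(y_{i-1})$ with probability $p_f(y_i)$. The measure $m$ is stationary, and the chain is the natural extension of $f$. We call its paths \emph{branches}, and write $\mathbf P_y$, $\mathbf E_y$ when $y_0=y$. Let $B=(Df)^{-1}$ and
$$
P_n=B(y_n)\cdots B(y_1)=Df^n(y_n)^{-1}.
$$
The exponents of these inverse matrices are $\chi_k=-\lambda_{d+1-k}$. For $0\le k\le d$, define
$$
u_{k,n}(y)=\mathbf E_y\log\|P_n\|_k,\qquad
l_{k,n}(y)=\min_{v\in\wedge^k\R^d,\ |v|=1}\mathbf E_y\log|P_nv|.
$$

\begin{lemma}\label{sandwich}
As elements of $L^1(m)$, $u_{k,n}$ and $l_{k,n}$ depend continuously on $f$. If $Z=f^{-1}(Z)$ is measurable, then
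$$
\int_Z l_{k,n}\,dm\le n\int_Z(\chi_1+\dots+\chi_k)\,dm\le\int_Z u_{k,n}\,dm .
$$
\end{lemma}

\begin{proof}
For almost every $y$, the point $y$ and all its preimages avoid the boundaries of the chart pieces. At such $y$ both functions are continuous in $f$, and dominated convergence gives the first claim.

The restriction of $m$ to $Z$ is stationary. Hence $\int_Zu_{k,n}=\int_Z\log\|(Df^n)^{-1}\|_k$ is subadditive in $n$, and after division by $n$ it decreases along multiples to $\int_Z(\chi_1+\dots+\chi_k)$. This is the upper bound. Following a single vector through $N$ blocks of length $n$, the Markov property gives $\int_Zu_{k,Nn}\ge N\int_Zl_{k,n}$. Divide by $N$ and let $N\to\infty$.
\end{proof}

Given $n$, $c>0$ and $1\le k<d$, we say that a branch is \emph{bad} for a unit vector $v\in\wedge^k\R^d$ if
$$
|P_nv|<e^{-\sqrt n}\|P_n\|_k\qquad\text{or}\qquad\Delta_k(P_n)<cn .
$$
Let $b(y)=\sum_{k}\sup_v\mathbf P_y(\text{bad for }v)$ and $\beta_{n,c}(f)=\int b\,dm$. Since $\Delta_k\ge0$,
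\begin{equation}\label{useb}
0\le u_{k,n}-l_{k,n}\le\sqrt n+Knb,\qquad 2u_{k,n}-u_{k-1,n}-u_{k+1,n}\ge cn(1-b),
\end{equation}
where $K$ depends only on bounds for $Df$ and its inverse. For $k=0$ and $k=d$ we have $u_{k,n}=l_{k,n}$.

Next we describe the perturbations. Let $G=\SL(d,\R)$ and $G_\eps=\{R\in G:\|R-I\|<\eps\}$, with $\eps$ small. Let $\mathcal H_\eps$ be the set of smooth diffeomorphisms $H$ of $\R^d$ that are supported in the ball $\{|x|<\frac12\}$ and satisfy $DH\in G_\eps$ everywhere. A probability measure on $G$ is \emph{$\eps$-admissible} if it is the law of $DH(\xi)$, where $H$ is a random element of $\mathcal H_\eps$ and $\xi$ is independent and uniform on $[-\frac12,\frac12]^d$. These laws form a convex set that contains $\delta_I$ and is invariant under conjugation by orthogonal matrices.

For $R\in G$ near $I$, the field $x\mapsto(\log R)x$ is divergence-free. Cutting off a primitive of the associated closed $(d-1)$-form and taking the time-one map, we obtain volume-preserving diffeomorphisms $H_R$, supported in $\{|x|<\frac12\}$, with the following properties: $H_R(x)=Rx$ on a fixed ball $\mathbb B$ about the origin, and $DH_R\to I$ uniformly as $R\to I$. Throughout, $\theta$ denotes normalized Haar measure on a small set $G_r$. Taking $R$ with law $\theta$, we see that for each $\eps$ some $\eps$-admissible law dominates a positive multiple of some $\theta$.

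A \emph{noise of size $\eps$} is a family $\nu=(\nu_x)_{x\in M}$ of $\eps$-admissible laws such that
\begin{itemize}
\item $\nu_x\ge\kappa\theta$ for some fixed $\kappa>0$ and $\theta$, and
\item $\nu_x$ is piecewise constant, that is, constant on each of finitely many disjoint open sets whose union has full measure.
\end{itemize}
Given $y$, call the pairs $(i,x)$ with $i\ge1$ and $f^i(x)=y$ \emph{nodes}, and attach to each an independent matrix $R(i,x)$ with law $\nu_x$. Along a branch, put
$$
\tilde P_n=R(n,y_n)B(y_n)\cdots R(1,y_1)B(y_1).
$$
We write $\E$ for averages over the random matrices, and later over random maps. By subadditivity, the following limit exists:
$$
\Gamma_k(\nu)=\lim_{n\to\infty}\frac1n\,\E\int\mathbf E_y\log\|\tilde P_n\|_k\,dm(y).
$$
The main step is to show that this random model can be imitated by elements of $\cE$.

\begin{prop}\label{main}
Let $f\in\cE$ and let $\nu$ be a noise of size $\eps$. There are $c>0$ and random smooth volume-preserving diffeomorphisms $h_n$, within $C^1$ distance $C\eps$ of the identity, such that the maps $g_n=f\circ h_n^{-1}\in\cE$ satisfy
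$$
\E\,\beta_{n,c}(g_n)\to0,\qquad \frac1n\,\E\int u_{k,n}(g_n)\,dm\to\Gamma_k(\nu)\quad(0\le k\le d).
$$
The constant $C$ depends only on the charts.
\end{prop}

We need two lemmas. The first concerns a single branch.

\begin{lemma}\label{gap}
Given $\kappa$ and $\theta$, there are $c,C>0$ with the following property. Let $B_i$ be invertible matrices, and let $R_i\in G$ be independent with laws dominating $\kappa\theta$. Then, for $1\le k<d$,
$$
\mathrm{Prob}\bigl(\Delta_k(R_nB_n\cdots R_1B_1)<2cn\bigr)\le Ce^{-cn}.
$$
\end{lemma}

\begin{proof}
Let $Y=(V^-,V^+)$ be a pair of subspaces $V^-\subset V^+$ of dimensions $k-1$ and $k+1$. The $k$-planes $V$ between them form a circle $C_Y$, which we equip with its rotation-invariant probability measure. An invertible matrix $A$ maps $C_Y$ to $C_{AY}$ with derivative
$$
J(A,Y,V)=|Av^-|\,|Av^+|\,/\,|Av|^2,
$$
where $v^\pm$ and $v$ are unit multivectors representing $V^\pm$ and $V$. Thus the operators $(T_A\phi)(Y,V)=J(A,Y,V)^{1/2}\phi(AY,AV)$ are isometries for the norm $\|\phi\|=\sup_Y\|\phi(Y,\cdot)\|_{L^2(C_Y)}$, and $T_{AA'}=T_{A'}T_A$. We claim that
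\begin{equation}\label{contract}
\|\E\,T_{R_i}\|\le e^{-2c}
\end{equation}
for some $c=c(\kappa,\theta)>0$.

Fix $Y$ and a small $\tau>0$. Let $S_0=I$. Let $S_1,S_2$ act as $\left(\begin{smallmatrix}1&\tau\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\\tau&1\end{smallmatrix}\right)$ in an orthonormal basis of $V^+\ominus V^-$, and as the identity on the orthogonal complement of this plane. They fix $Y$, so they induce unitary operators $\pi_0,\pi_1,\pi_2$ on $L^2(C_Y)$. The number $\varrho=\frac13\|\pi_0+\pi_1+\pi_2\|$ does not depend on $Y$. If it were equal to one, there would be unit vectors $\phi_N$ with $\pi_a\phi_N-\phi_N\to0$ for $a=1,2$. A weak limit of the densities $|\phi_N|^2$ would then be invariant under $S_1$ and $S_2$. This is impossible, because the only invariant probability measure of a parabolic map sits at its fixed point. So $\varrho<1$.

Let $R$ be Haar distributed on $G_{r/2}$, and let $a$ be independent and uniform on $\{0,1,2\}$. Haar measure is bi-invariant. Hence, for small $\tau$, the law of $R_i$ dominates $\kappa'$ times the law of $RS_a$, where $\kappa'>0$ is independent of $Y$. Since $(T_{RS_a}\phi)(Y,\cdot)=\pi_a[(T_R\phi)(Y,\cdot)]$, we get
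$$
\|(\E\,T_{R_i}\phi)(Y,\cdot)\|_{L^2}\le(1-\kappa'+\kappa'\varrho)\|\phi\|.
$$
This proves \eqref{contract}.

Now let $A=R_nB_n\cdots R_1B_1$. By independence, $\|\E\,T_A1\|\le e^{-2cn}$. Choose $Y$, and then $V$, uniformly at random. We have $|Av|\le\|A\|_k$ and $|Av^\pm|\ge\|A\|_{k\pm1}|\langle v^\pm,w^\pm\rangle|$ for suitable decomposable unit vectors $w^\pm$. The laws of $|\langle v^\pm,w^\pm\rangle|$ do not depend on $A$ and have no atom at zero. So the average of $J^{1/2}$ is at least $C^{-1}e^{-\Delta_k(A)/2}$. It follows that $\E\,e^{-\Delta_k(A)/2}\le Ce^{-2cn}$, and Markov's inequality finishes the proof.
\end{proof}

We will use Remez's inequality \cite{bg}: a polynomial $q$ of degree at most $D$ on a cube satisfies $|q|\le\tau\sup|q|$ on at most a fraction $C\tau^{1/D}$ of the cube, where $C$ depends only on $D$ and the dimension. Near $I$, all matrix entries but the last are coordinates on $G$, and the last is a rational function of them. Since $G$ is connected and analytic, we obtain the following. For a compact family of polynomials of bounded degree, none vanishing identically on $G^N$, there are $C,\alpha>0$ such that every member obeys
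\begin{equation}\label{remez}
\theta^{\otimes N}\{|q|\le\tau\}\le C\tau^\alpha\quad\text{for all }\tau>0 .
\end{equation}

The second lemma is where non-invertibility enters. Note that the supremum is inside the expectation, so $v$ may depend on all the random matrices.

\begin{lemma}\label{tree}
For every noise and $1\le k<d$,
$$
\lim_{n\to\infty}\E\int\sup_{|v|=1}\mathbf P_y\bigl(|\tilde P_nv|<e^{1-\sqrt n}\|\tilde P_n\|_k\bigr)\,dm(y)=0 .
$$
\end{lemma}

\begin{proof}
Let $N=\dim\wedge^k\R^d$. Choose $N$ independent branches starting at the same $y$, with products $\tilde P^{(1)},\dots,\tilde P^{(N)}$. The $N$th power of the supremum is at most the probability, over these branches, of the event
$$
\mathcal A=\bigl\{\text{some unit $v$ has } |\tilde P^{(a)}v|<e^{1-\sqrt n}\|\tilde P^{(a)}\|_k\text{ for all }a\bigr\}.
$$
By Jensen's inequality, it suffices to show that the total probability of $\mathcal A$ tends to zero.

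Fix an integer $\ell$ and let $n>2\ell$. Two branches agree at step $\ell$ with probability at most $(\max p_f)^\ell$, and once they have separated they share no further node. We may generate the random matrices by marking each node independently with probability $\kappa$, using the law $\theta$ at marked nodes, and using the normalized remainder of $\nu_x$ at the others. Outside an event of probability at most
$$
N^2(\max p_f)^\ell+N(1-\kappa)^\ell,
$$
the branches are distinct at step $\ell$ and each contains a marked node of depth in $(\ell,2\ell]$. Select the first such node on each branch. Condition on the branches, the marks, and the matrices at all other nodes. Then
$$
\tilde P^{(a)}=A_aR_aA_a',
$$
where $A_a$ and $A_a'$ are fixed, $R_1,\dots,R_N$ are independent with law $\theta$, and $A'_a$ and its inverse are bounded in terms of $\ell$.

Choose unit vectors $w_a$ with $|A_az|\ge\|A_a\|_k|\langle w_a,z\rangle|$ for all $z\in\wedge^k\R^d$. The linear forms $\xi_a(v)=\langle w_a,R_aA_a'v\rangle$ then satisfy
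$$
|\tilde P^{(a)}v|\ge C_\ell^{-1}\|\tilde P^{(a)}\|_k\,|\xi_a(v)| .
$$
As these forms are bounded in terms of $\ell$, the event $\mathcal A$ forces $q=\det(\xi_1,\dots,\xi_N)$ to obey $|q|\le C'_\ell e^{-\sqrt n}$. The group $G$ acts irreducibly on $\wedge^k\R^d$, so each $\xi_a$ spans the dual space as $R_a$ varies. Hence $q$ is a polynomial in $R_1,\dots,R_N$ that does not vanish identically on $G^N$. The parameters $w_a$, $A_a'$ lie in a compact set. By \eqref{remez}, the conditional probability of $\mathcal A$ tends to zero uniformly as $n\to\infty$. Finally, let $\ell\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{main}.]
Take $c$ from Lemma~\ref{gap} and fix $n$. The periodic points of $f$ form a null set: if $F$ is the set of fixed points of $f^i$, then $m(F)=\int_F|\det Df^i|\,dm\ge(\max p_f)^{-i}m(F)$. So for almost every $y$, the nodes of depth at most $n$ lie at distinct points of $M$.

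Choose finitely many disjoint open coordinate cubes, each contained in one chart piece and in one of the sets on which $\nu_x$ is constant. Call $y$ \emph{regular} if it lies in a chart piece and its nodes of depth at most $n$ lie in cubes, no two in the same cube. If the cubes are small enough and cover enough of $M$, the non-regular points have measure less than $1/n$.

Let $\delta>0$. Independently for each cube $Q$, choose a random $H_Q\in\mathcal H_\eps$ that represents the value of $\nu$ on $Q$, and an independent, uniformly translated tiling of the chart by cubes of side $\delta$. On each tile contained in $Q$, let $h$ be the rescaled copy of $H_Q$. Elsewhere, let $h$ be the identity. Then $h$ is smooth, preserves $m$, moves points by $O(\delta)$, and satisfies $Dh\in G_\eps$. If $x\in Q$ is farther than $\sqrt d\,\delta$ from $\partial Q$, then $Dh(x)$ has law $\nu_x$.

Let $g=f\circ h^{-1}$. The preimages of a point $z$ under $g$ are the points $h(x)$ with $f(x)=z$, and
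$$
p_g(h(x))=p_f(x),\qquad Dg(h(x))^{-1}=Dh(x)B(x).
$$
Let $y$ be regular. As $\delta\to0$, the points $x$ that occur in its tree of $g$-preimages converge to the corresponding nodes for $f$, uniformly in the random choices. For small $\delta$, they therefore lie well inside the same cubes as those nodes. The position of each such $x$ depends only on the choices made in the cubes of its ancestors. If we reveal the cubes in order of depth, we see that the matrices $Dh(x)$ are independent and have exactly the laws of the matrices $R(i,x)$.

Under this coupling, the weights of the branches converge to those for $f$, and the products $P_n$ for $g$ differ from $\tilde P_n$ by $o(1)$ as $\delta\to0$. In particular, for small $\delta$, a branch that is bad for $v$ has $|\tilde P_nv|<e^{1-\sqrt n}\|\tilde P_n\|_k$ or $\Delta_k(\tilde P_n)<2cn$. We now integrate over $y$, using bounded convergence, and let $h_n$ be $h$ with $\delta$ sufficiently small. The non-regular points contribute $O(1/n)$ to $\beta_{n,c}$ and to $\frac1n\int u_{k,n}$. Lemmas~\ref{gap} and~\ref{tree} give the first limit, and the definition of $\Gamma_k$ gives the second.
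\end{proof}

\begin{proof}[Proof of Theorem~\ref{simple}.]
Put $F_{k,n}=2l_{k,n}-u_{k-1,n}-u_{k+1,n}$. By Lemma~\ref{sandwich},
\begin{equation}\label{F}
\int_ZF_{k,n}\,dm\le n\int_Z(\chi_k-\chi_{k+1})\,dm
\end{equation}
for every invariant set $Z$. For $\gamma>0$, let $\mathcal U_\gamma$ be the set of maps in $\cE$ for which there are $n$ and $a>0$ with
$$
\int(a-F_{k,n})_+\,dm<\gamma a\qquad\text{for all } 1\le k<d .
$$
This set is open by Lemma~\ref{sandwich}. From \eqref{useb},
$$
F_{k,n}\ge cn-2\sqrt n-(c+2K)nb .
$$
Taking $a=cn/2$, we see that a map belongs to $\mathcal U_\gamma$ as soon as $n$ is large and $\beta_{n,c}$ is small. By Proposition~\ref{main}, applied with noises of arbitrarily small size, $\mathcal U_\gamma$ is dense.

Let $f\in\mathcal U_\gamma$ and $Z=\{\chi_k=\chi_{k+1}\}$. Then \eqref{F} gives
$$
0\ge\int_ZF_{k,n}\,dm\ge a\,(m(Z)-\gamma),
$$
so $m(Z)\le\gamma$. The theorem therefore holds on $\bigcap_{i\ge1}\mathcal U_{1/i}$.
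\end{proof}

To prove Theorem~\ref{nonzero}, we need two noises that give different values to a prescribed exponent. We cannot simply multiply the derivative by a fixed diagonal matrix, because every admissible law has mean $I$. The next lemma provides a substitute. Let $\Pi_k$ be the orthogonal projection onto $e_1\wedge\dots\wedge e_k$, with $\Pi_0=1$.

\begin{lemma}\label{pair}
Let $1\le j\le d$ and let $\eps$ be small. There are $3\eps$-admissible laws $\nu^\pm$, each dominating a positive multiple of some $\theta$, and constants $a,\gamma,C>0$ such that
$$
\Psi(A',A)=\int\log\frac{\|A'RA\|_j}{\|A'RA\|_{j-1}}\,d(\nu^+-\nu^-)(R)
$$
satisfies $\Psi\ge-C$ for all invertible $A,A'$, and $\Psi\ge a$ whenever
\begin{equation}\label{aligned}
\|(1-\Pi_k){\wedge^k}A\|\le\gamma\|A\|_k\quad\text{for }k=j-1,\,j .
\end{equation}
\end{lemma}

\begin{proof}
Fix a cube in $\mathbb B$ whose volume $\omega$ is at most half that of $\mathbb B$. Given a random $H$ representing an admissible law $\mu$, let $\hat H$ be its copy rescaled to this cube. Passing from $H_R$ to $H_R\circ\hat H$ changes the law of the derivative by
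\begin{equation}\label{insert}
\omega\,(R\mu-\delta_R),
\end{equation}
where $R\mu$ is the image of $\mu$ under $S\mapsto RS$.

We first show that there is no continuous function $\Phi$ on $\overline{G_\eps}$ such that
\begin{itemize}
\item[(i)] $\int\Phi\,d\mu=\Phi(I)$ for every $\eps$-admissible $\mu$, and
\item[(ii)] $\Phi(S)=\Phi(I)+\log S_{jj}$ for every diagonal $S\in G_\eps$.
\end{itemize}
Suppose that (i) holds. By \eqref{insert}, $\int\Phi(RS)\,d\mu(S)=\Phi(R)$ for all $R$ near $I$ and all $\eps'$-admissible $\mu$, provided $\eps'$ is small. Let $e,e'$ be orthonormal vectors, and put $Ex=\langle e',x\rangle e$. Let $0\le\phi\le1$ be a smooth cutoff supported in $\{|x|<\frac12\}$, and for small $s$ and large $L$ set
$$
w(x)=-sL^{-2}\phi(x)\cos L\langle e',x\rangle .
$$
The field $(\partial_{e'}w)e-(\partial_ew)e'$ is divergence-free. It has size $O(L^{-1})$, and its $e'$ component is $O(L^{-2})$. Since $E^2=0$, its time-one map has derivative
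$$
I+s\phi(x)\cos\bigl(L\langle e',x\rangle\bigr)E+O(L^{-1}).
$$
Letting $L\to\infty$, and then letting $\phi$ tend to the indicator function of the ball, we find
$$
\Phi(R)=\frac1{2\pi}\int_0^{2\pi}\Phi\bigl(R(I+s\cos\vartheta\,E)\bigr)\,d\vartheta .
$$
A continuous function on an interval with this mean value property is affine, by the maximum principle. So, near $I$, the function $\Phi$ is affine along each line $s\mapsto R(I+sE)$ with $E$ nilpotent of rank one.

Work in the plane of $e_j$ and one other coordinate vector, and let $U(s)$, $V(s)$ be the upper and lower triangular unipotent matrices there. The class of matrices $E$ above is invariant under conjugation. Hence $\Phi(U(s_1)V(s_2)U(s_3)V(s_4))$ is affine in each small variable $s_i$, and so it is a polynomial. For a fixed small $\sigma\neq0$ and $z$ near $1$,
$$
\begin{pmatrix}z&0\\0&z^{-1}\end{pmatrix}
=U(\sigma)\,V\Bigl(\frac{z-1}{\sigma}\Bigr)\,U\Bigl(-\frac{\sigma}{z}\Bigr)\,V\Bigl(-\frac{z(z-1)}{\sigma}\Bigr).
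$$
Thus the value of $\Phi$ at this matrix is a rational function of $z$, which contradicts (ii).

Now choose $\theta$ so that $H_R\in\mathcal H_\eps$ for $\theta$-almost every $R$. For operators $X,X'$ of norm one on $\wedge^k\R^d$ and $S\in\overline{G_\eps}$, let
$$
\psi_k(X',X,S)=\int\log\|X'\,{\wedge^k}(RS)\,X\|\,d\theta(R).
$$
By irreducibility, the squared Hilbert--Schmidt norm of $X'\,{\wedge^k}(RS)\,X$ is a polynomial in $R$ that does not vanish identically on $G$. So \eqref{remez} makes the logarithms uniformly integrable, and $\psi_k$ is jointly continuous. Let $\mathcal F$ be the set of functions
$$
\Phi(S)=\psi_j(X_j',X_j,S)-\psi_{j-1}(X'_{j-1},X_{j-1},S)
$$
with $X_k=\Pi_kX_k$ for $k=j-1,j$. It is compact in $C(\overline{G_\eps})$, and each of its members satisfies (ii).

As $\mu^\pm$ range over the $\eps$-admissible laws, the multiples of the functions $\Phi\mapsto\int\Phi\,d(\mu^+-\mu^-)$ form a linear subspace of $C(\mathcal F)$. This subspace contains a strictly positive function. Otherwise, by the Hahn--Banach theorem, it would be annihilated by a probability measure on $\mathcal F$, whose barycenter would satisfy both (i) and (ii). Fix $\mu^\pm$ with $\int\Phi\,d(\mu^+-\mu^-)>0$ for all $\Phi\in\mathcal F$.

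Let $\nu^\pm$ be the laws represented by $H_R\circ\hat H^\pm$, where $H^\pm$ represents $\mu^\pm$ and $R$ is independent with law $\theta$. They are $3\eps$-admissible and dominate $\omega\theta$. By \eqref{insert},
$$
\Psi(A',A)=\omega\int(\psi_j-\psi_{j-1})\,d(\mu^+-\mu^-),
$$
evaluated at $X_k'={\wedge^k}A'/\|A'\|_k$ and $X_k={\wedge^k}A/\|A\|_k$. The right side is continuous on a compact product of spheres, and it is positive where $X_k=\Pi_kX_k$ for $k=j-1,j$. Both assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nonzero}.]
By \eqref{F} with $Z=M$, the integrated exponents are distinct on the open and dense set $\mathcal U_1$. It remains to show, for each $j$, that every non-empty open set $\mathcal N\subset\cE$ has a non-empty open subset on which $\int\chi_j\,dm\ne0$.

Choose $\eps$ and a non-empty open $\mathcal N'\subset\mathcal N$ so small that the perturbations of Proposition~\ref{main}, for noises of size $3\eps$, take $\mathcal N'$ into $\mathcal N$. Take $\nu^\pm,a,\gamma,C$ from Lemma~\ref{pair}, and choose $\eta\in(0,\frac13)$ with $a(1-3\eta)-3C\eta\ge a/2$. Proposition~\ref{main}, applied with a much smaller noise, provides $f\in\mathcal N'$, $c>0$ and $n_0$ such that
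$$
\beta_{n_0,c}(f)<\eta,\qquad e^{\sqrt{n_0}-cn_0}<\gamma/2 .
$$

Write the singular value decomposition of $Df^{n_0}(x)^{-1}$ as $O(x)\,\mathrm{diag}(s_1,\dots,s_d)\,O'(x)$, with $O$ measurable. Choose a piecewise constant orthogonal matrix function $\tilde O$ such that $\|{\wedge^k}\tilde O-{\wedge^k}O\|<\gamma/2$ for all $k$, outside a set of measure $\eta$. With $t=\eta/n_0$, define two noises of size $3\eps$ by
$$
\nu^\pm_x=(1-t)\delta_I+t\,\tilde O(x)\,\nu^\pm\,\tilde O(x)^{-1}.
$$
Let $\chi^\pm$ be the corresponding values of $\Gamma_j-\Gamma_{j-1}$. We claim that
\begin{equation}\label{differ}
\chi^+-\chi^-\ge ta/2 .
\end{equation}

Let $y_0$ have law $m$. In the product $\tilde P_n$, change the noise from $\nu^-_x$ to $\nu^+_x$ one step at a time. The change at step $i$ alters the expectation of $\log(\|\tilde P_n\|_j/\|\tilde P_n\|_{j-1})$ by $t$ times the expectation of
$$
\Psi\bigl(A'\tilde O(y_i),\,\tilde O(y_i)^{-1}A\bigr).
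$$
Here $A=B(y_i)\tilde P_{i-1}$, and $A'$ is the product of the factors after step $i$.

Let $i>n_0$. Outside an event of probability $\eta$, the random matrices at steps $i-n_0+1,\dots,i-1$ all equal $I$. Then $A=P\tilde P_{i-n_0}$, with $P=Df^{n_0}(y_i)^{-1}$. For $1\le k<d$, let $v_k$ be a top left singular vector of ${\wedge^k}\tilde P_{i-n_0}$, so that
$$
\|A\|_k\ge|Pv_k|\,\|\tilde P_{i-n_0}\|_k .
$$
The vectors $v_k$ are determined at time $i-n_0$. By the Markov property and stationarity, outside a further event of probability $\eta$, the next $n_0$ steps are not bad for any $v_k$. In that case,
$$
\|(1-\Pi_k){\wedge^k}(O(y_i)^{-1}A)\|\le e^{-\Delta_k(P)}\|P\|_k\|\tilde P_{i-n_0}\|_k\le\tfrac\gamma2\|A\|_k .
$$
For $k=0$ and $k=d$, the left side vanishes. Thus $\tilde O(y_i)^{-1}A$ satisfies \eqref{aligned} with probability at least $1-3\eta$. By Lemma~\ref{pair}, step $i$ contributes at least $ta/2$. Each of the first $n_0$ steps contributes at least $-tC$, and \eqref{differ} follows.

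In particular, one of the two noises has $\Gamma_j\ne\Gamma_{j-1}$. Apply Proposition~\ref{main} to it. For $g\in\cE$, put
\begin{align*}
X_n(g)&=\frac1n\int(u_{j,n}-u_{j-1,n})\,dm,\\
Y_n(g)&=\frac1n\int(u_{j,n}-l_{j,n}+u_{j-1,n}-l_{j-1,n})\,dm .
\end{align*}
Then $\E X_n(g_n)\to\Gamma_j-\Gamma_{j-1}\ne0$, while $\E Y_n(g_n)\to0$ by \eqref{useb}. So for large $n$, some realization $g\in\mathcal N$ satisfies $|X_n(g)|>Y_n(g)$. By Lemma~\ref{sandwich}, this condition is open and $|\int\chi_j\,dm-X_n|\le Y_n$. Hence $\int\chi_j\,dm\neq0$ near $g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cocycle}.]
Disintegrate $\mu=\int\mu_y\,d\mu(y)$, with $\mu_y$ carried by $T^{-1}(y)$, and use the $\mu_y$ as transition probabilities for the branches. For a cocycle $A$, put $B=A^{-1}$. The inequalities of Lemma~\ref{sandwich}, as well as \eqref{useb} and \eqref{F}, hold with the same proofs. The conditions
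\begin{equation}\label{open}
\int F_{k,n}\,d\mu>0,\qquad 1\le k<d,
\end{equation}
are open in $C(X,G)$, and by ergodicity they imply that the exponents are distinct. We show that they can be met near any $A$.

By hypothesis, $p(x)=\mu_{Tx}(\{x\})$ is less than one on a set of positive measure. Two independent branches with the same starting point agree up to step $\ell$ with probability
$$
\int p(x)\,p(Tx)\cdots p(T^{\ell-1}x)\,d\mu(x),
$$
which tends to zero by ergodicity. This replaces the bound $(\max p_f)^\ell$ in the proof of Lemma~\ref{tree}. Moreover, $\mu$ gives no mass to periodic points, for otherwise it would be carried by one periodic orbit. So distinct nodes on finitely many branches almost surely lie at distinct points.

Take a finite Borel partition of $X$, and let $R(x)$ be constant on each cell, with independent values of law $\theta$. The proofs of Lemmas~\ref{gap} and~\ref{tree} involve at most $N$ branches of length $n$ at a time. For fixed $n$, the probability that two distinct nodes on these branches share a cell tends to zero with the mesh of the partition. Choosing $n$ large and then the partition fine, we can therefore make $\E\,\beta_{n,c}(AR^{-1})$ as small as we like. By \eqref{useb}, some realization of $AR^{-1}$ satisfies \eqref{open}.

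Finally, by the theorems of Lusin and Tietze, we may alter $\log R$ on a set of arbitrarily small measure so that it becomes continuous, traceless and no larger in supremum norm. Since every $y_i$ has law $\mu$, this changes the integrals in \eqref{open} arbitrarily little. As the support of $\theta$ may be taken arbitrarily close to $I$, the proof is complete.
\end{proof}

\noindent\textit{Remark.} All perturbations in the proofs of Theorems~\ref{simple} and~\ref{nonzero} are compositions with volume-preserving diffeomorphisms. Both theorems therefore also hold within the class of maps of constant Jacobian. The argument cannot work for diffeomorphisms, and it breaks down at Lemma~\ref{tree}: when a point has only one past, $v$ can be chosen in the slowest direction of that past.

\end{document}
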